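\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\def\ra{\rightarrow}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\cZ{{\mathcal Z}}
\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\fS{{\mathfrak S}}
\def\eps{\varepsilon}
\def\CH{\mathrm{CH}}
\def\Ch{\mathrm{Ch}}
\def\Gr{\mathrm{Gr}}
\def\Pic{\mathrm{Pic}}

\title[Planes on cubic hypersurfaces]{The variety of planes on a very general cubic hypersurface is not stably rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

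\begin{document}

\begin{abstract}
The planes on a very general complex cubic hypersurface, of any dimension at least five, form a variety that is neither stably rational nor retract rational.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the variety of planes
$$
F(X)=\{\Pi\in \Gr(3,n+2) : \bP(\Pi)\subset X\}
$$
on a complex cubic hypersurface $X\subset \bP^{n+1}$. For general $X$ it is empty when $n\le 4$. When $n\ge 5$ it is smooth and connected, with
\begin{equation}
\label{eqn:numerics}
\dim F(X)=3n-13,\qquad \omega_{F(X)}=\cO(8-n).
\end{equation}
Thus $F(X)$ is Fano for $n\ge 9$, and it is unirational for large $n$. These facts can be found in Debarre--Manivel \cite{DM}. To our knowledge, the literature leaves open whether these Fano varieties are stably rational. We answer this in every dimension:

\begin{theo}
\label{theo:main}
Let $X$ be a very general complex cubic hypersurface of dimension $n\ge 5$. Then $F(X)$ is not retract rational. In particular, it is not stably rational.
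\end{theo}

The conclusion holds whenever the coefficients of $X$ are algebraically independent over $\bQ$.

The proof uses specialization, as introduced by Voisin \cite{Voisin} and developed, for $R$-equivalence as well as for zero-cycles, by Colliot-Th\'el\`ene--Pirutka \cite{CTP}. Building on Schreieder's work \cite{Sch}, Hotchkiss \cite{Hot} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} have shown that very general hypersurfaces of degree at least four are stably irrational in every positive dimension. Much less is known in degree three. Very general cubic threefolds are stably irrational \cite{EGFS}, while some smooth cubics in each dimension at least three are stably rational \cite{TZ}. Our argument does not decide the question for $X$ itself or for its variety of lines; see Remark~\ref{rema:lines}.

In place of an unramified cohomology class, we look for a component of a degeneration of $F(X)$ with two properties:
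\begin{itemize}
\item[({\bf B})] Base: it is fibered over a variety that is not uniruled;
\item[({\bf F})] Fiber: after a finite extension, its generic fiber is birational to a product of affine varieties, none of whose generic points is $R$-equivalent to a point at infinity.
\end{itemize}
Together they confine chains of rational curves starting at the generic point to a single chart. The rest of the special fiber never has to be examined.

We use the degeneration
\begin{equation}
\label{eqn:example}
\det A-\lambda\det A'+\eps^2\bigl(z^3-A_{11}^2z+\ell y_1^2+y_1y_2^2+\dots+y_{k-1}y_k^2\bigr)+\eps^3h=0.
\end{equation}
Here $k=n-8$, the pair $(A,A')$ ranges over a nine-dimensional space of pairs of symmetric $3\times 3$ matrices, $\ell$ is a linear form on this space, and $h$ is a very general cubic form. The cubic sevenfold $\det A=\lambda\det A'$ is singular along an Enriques surface $S$, and the planes in it that meet $S$ in three points form the base. At each of these three points the Hessian has rank six and contains two hyperbolic planes. The equations of $F(X)$ remove both, and leave a hypersurface of the form
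\begin{equation}
\label{eqn:chain}
\xi^2+b\eta^2+z^3-z+ty_1^2+y_1y_2^2+\dots+y_{k-1}y_k^2=0.
\end{equation}
For $k=0$ this would be a Ch\^atelet surface. A second specialization, at $t=0$, produces an action of a cyclic group of order $2^k$. Passing to fixed loci then removes the $y_j$ one at a time, which is why $n$ can be arbitrarily large.

The idea of making a form of low degree singular along a nonlinear subvariety, and finding the reference variety in the normal bundle, is taken from \cite{BBPZ}. Diagonals on open subvarieties are used as obstructions in \cite{LS}. Restriction to the fixed locus of an involution is a standard device for Chow groups modulo two; see, e.g., \cite{Brosnan}.

Section~\ref{sect:geometry} constructs the base and verifies (B). Section~\ref{sect:special} computes the relevant part of the special fiber, and Section~\ref{sect:diagonal} verifies (F). Theorem~\ref{theo:main} is deduced in Section~\ref{sect:proof}. All fields of definition contain $\bC$. We write $\Ch=\CH/2$, and $\{i,j,l\}=\{1,2,3\}$ when indexing triples. Recall that \emph{$R$-equivalence} on the $L$-points of a projective scheme $Y$ is generated by $\gamma(0)\sim\gamma(\infty)$, for morphisms $\gamma:\bP^1_L\ra Y_L$.

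\section{Geometry of trisecant planes}
\label{sect:geometry}

Let $(x,x')$ be homogeneous coordinates on $\bP^5$, where $x$ and $x'$ are column vectors of length three. For general ternary quadratic forms $q_m,q'_m$, the surface
$$
\tilde S=\{q_m(x)+q'_m(x')=0,\ m=1,2,3\}\subset\bP^5
$$
is a smooth K3 surface, disjoint from the planes $x=0$ and $x'=0$. The involution $\iota(x,x')=(x,-x')$ acts freely on it, and $S=\tilde S/\iota$ is an Enriques surface.

The three equations are linear in the symmetric matrices
$$
A=xx^{\mathsf T},\qquad A'=x'x'^{\mathsf T}.
$$
They define a subspace $V$, of dimension nine, in the space of pairs $(A,A')$, and we obtain an embedding $S\subset\bP(V)$. The image spans $\bP(V)$, since every quadric containing $\tilde S$ is a combination of the three given ones. For $v\neq 0$ in the cone over $S$, let $V_v\subset V$ be the tangent space to the cone. It has dimension three and contains $v$.

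For $\lambda\in\bC^\times$, consider the cubic form
$$
f=\det A-\lambda\det A'
$$
on $V$, and the symmetric trilinear form $\phi$ with $\phi(v,v,v)=f(v)$. The determinant is singular at matrices of rank one, so
\begin{equation}
\label{eqn:singular}
\phi(v,v,\cdot)=0\quad\text{for } v\in S.
\end{equation}
The Hessian $H_v(a)=3\phi(v,a,a)$ is the coefficient of $\eps^2$ in $f(v+\eps a)$.

Let $v$ be a point of the cone, over any field, with $A_{11}(v)=1$ and $b:=A'_{11}(v)\neq0$. Unipotent changes of basis bring its two matrices to $\mathrm{diag}(1,0,0)$ and $\mathrm{diag}(b,0,0)$. On the space of all pairs of symmetric matrices, the Hessian is then
$$
(a_{22}a_{33}-a_{23}^2)-\lambda b\,(a'_{22}a'_{33}-a_{23}'^{\,2}).
$$
Its kernel is the tangent space to the locus of pairs of rank one. Smoothness of $\tilde S$ says that $V$ is transverse to this kernel. Hence $H_v$ has kernel $V_v$, and on $V/V_v$ we have
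\begin{equation}
\label{eqn:hessian}
H_v\simeq \mathbb H\perp\mathbb H\perp\langle 1,b\rangle,
\end{equation}
where $\mathbb H$ is the hyperbolic plane. As a rational function on $S$,
$$
b=A'_{11}/A_{11}
$$
is the square of an anti-invariant function on $\tilde S$. Thus $\bC(\tilde S)=\bC(S)(\sqrt b)$.

Now take three points $p_i=(x_i,x_i')$ of $\tilde S$, with images $v_i\in V$. We have
\begin{equation}
\label{eqn:triangle}
f(s_1v_1+s_2v_2+s_3v_3)=s_1s_2s_3\,\det(x'_1,x'_2,x'_3)^2\,(\rho^2-\lambda),
\end{equation}
where
$$
\rho=\frac{\det(x_1,x_2,x_3)}{\det(x'_1,x'_2,x'_3)}.
$$
The rational function $\rho$ on $\tilde S^3$ is symmetric, and changes sign when $\iota$ is applied to one factor. In particular, it is nonconstant in each factor. Let $\Omega\subset \tilde S^3$ be the open subset where, for each $i$:
\begin{itemize}
\item both determinants, $A_{11}(v_i)$, and $A'_{11}(v_i)$ are nonzero;
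\item the differential of $\rho$ along the $i$th factor is nonzero;
\item $v_j$ and $v_l$ are linearly independent modulo $V_{v_i}$.
\end{itemize}
It is dense, because $S$ spans $\bP(V)$. It is invariant under $\fS_3$ and the three involutions. Choose $\mu$ with $\mu^2=\lambda$, put $\tilde\Theta=\Omega\cap\{\rho=\mu\}$, and let $\Theta\subset S^3$ be its image. Equivalently, $\Theta$ is the smooth hypersurface $\rho^2=\lambda$ in the image of $\Omega$.

\begin{prop}
\label{prop:base}
For very general $\lambda$, the fivefold $\Theta$ has the following properties.
\begin{enumerate}
\item It is irreducible, and each projection $\Theta\ra S$ is dominant with geometrically integral generic fiber.
\item For $(v_1,v_2,v_3)\in\Theta$, the form $f$ vanishes on $\Pi=\langle v_1,v_2,v_3\rangle$, and $\phi(\cdot,v_j,v_l)$ is nonzero on $V_{v_i}$.
\item The image of $\Theta$ in $\Gr(3,V)$ has dimension five and is not uniruled.
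\end{enumerate}
\end{prop}

\begin{proof}
(1) The fiber of the dominant morphism
$$
(p_1,p_2,\rho):\Omega\ra \tilde S^2\times\bG_m
$$
over $(p_1,p_2,\mu)$ is open in the section of $\tilde S$ by the hyperplane
\begin{equation}
\label{eqn:hyperplane}
\det(x_1,x_2,x)=\mu\det(x_1',x_2',x').
\end{equation}
We claim that a general hyperplane $\alpha(x)=\alpha'(x')$ has this form. The equations $\alpha(x)=\alpha'(x')=0$ cut out eight distinct points of $\tilde S$. The $q_m$ restrict to a basis of the quadratic forms on $\ker\alpha$, and likewise the $q_m'$ on $\ker\alpha'$. So at these points each of $x,x'$ determines the other up to sign. Choose two of the points with $p_2\neq p_1,\iota(p_1)$. Then $x_1,x_2$ span $\ker\alpha$ and $x_1',x_2'$ span $\ker\alpha'$, which proves the claim.

By Bertini's theorem, the general section \eqref{eqn:hyperplane} is irreducible. Hence $\bC(\tilde S^2\times \bG_m)$ is algebraically closed in $\bC(\Omega)$, and so are $\bC(\tilde S\times\bG_m)$ and $\bC(\bG_m)$. For general $\mu$, it follows that $\tilde\Theta$ is irreducible and dominates the first factor $\tilde S$ with irreducible general fiber. The fiber of $\tilde\Theta$ over $p_1$ maps onto the fiber of $\Theta$ over $v_1$, since we can adjust the sign of $\rho$ by changing $p_2$. This gives (1) for the first projection, and the others follow by symmetry.

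(2) The first assertion follows from \eqref{eqn:triangle}. The coefficient of $s_1s_2s_3$ there is $6\phi(v_1,v_2,v_3)$. Differentiating it along the $i$th factor gives the second.

(3) Suppose that $v=\sum s_iv_i$ lies in the cone over $S$. By \eqref{eqn:singular},
$$
s_1s_2\,\phi(v_1,v_2,\cdot)+s_1s_3\,\phi(v_1,v_3,\cdot)+s_2s_3\,\phi(v_2,v_3,\cdot)=0.
$$
Restricting to $V_{v_i}$ and using (2), we find $s_js_l=0$. Thus $\bP(\Pi)\cap S=\{v_1,v_2,v_3\}$, and the image of $\Theta$ is birational to $\Theta/\fS_3$.

As $\lambda$ varies, the varieties $\Theta/\fS_3$ are disjoint locally closed hypersurfaces in the Hilbert scheme $S^{[3]}$. This is a smooth projective variety with torsion canonical bundle (see \cite{OS}). Its rational curves therefore lie in countably many proper closed subsets. Each subset contains only finitely many of our hypersurfaces, so a very general hypersurface is not uniruled.
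\end{proof}

We fix such a $\lambda$. We also fix a general linear form $\ell$ on $V$, and put
$$
\Gamma=S\cap\{\ell=0\},\qquad t=\ell/A_{11}\in\bC(S).
$$
The preimage of $\Gamma$ in $\tilde S$ is a smooth ample curve, hence connected. Thus $t$ is a uniformizer along $\Gamma$, and
\begin{equation}
\label{eqn:nonsquare}
b \text{ is a unit along $\Gamma$ whose residue is not a square in } \bC(\Gamma).
\end{equation}
Since $\ell$ is general, the three projections $\Theta\ra S$ are smooth, with geometrically integral fiber, over the generic point of $\Gamma$.

\section{Equations of the special fiber}
\label{sect:special}

Let $k\ge1$ and $n=k+8$. Write $w=(z,y_1,\dots,y_k)$ for coordinates on $\bC^{k+1}$, and set
$$
g(v,w)=z^3-A_{11}(v)^2z+\ell(v)y_1^2+\sum_{m=2}^k y_{m-1}y_m^2.
$$
Let $h$ be a cubic form on $V\oplus\bC^{k+1}$ whose coefficients are algebraically independent over the field generated by those of $f$ and $g$. Equation \eqref{eqn:example} reads
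$$
f_\eps:=f+\eps^2g+\eps^3h=0.
$$
Let $F_\eps$ be the variety of planes on this cubic, over $\bC((\eps))$.

Put $M=\Gr(3,V\oplus\bC^{k+1})$. The subspaces that project injectively to $V$ form an open subset of $M$. It is a vector bundle over $\Gr(3,V)$, with fiber $\mathrm{Hom}(\Pi,\bC^{k+1})$ over $\Pi$. Let $T\subset\Gr(3,V)$ be a smooth locally closed subvariety that is dense in the image of $\Theta$, and let $\Sigma\subset M$ be its preimage in this bundle.

Let $\cM$ be the blowup of $M\times\mathrm{Spec}\,\bC[[\eps]]$ along $\overline\Sigma\times\{0\}$. The total space $N$ of the normal bundle of $\Sigma$ in $M$ is an open subset of the special fiber $\cM_0$. We write
$$
\pi:N\ra\Sigma\ra T
$$
for the projection. Let $\cF\subset\cM$ be the closure of $F_\eps$, with special fiber $\cF_0$.

Put $K=\bC(\Theta)$, a finite extension of $\bC(T)$. Let $b_i,t_i\in K$ be the pullbacks of $b,t$ under the $i$th projection. The $b_i$ are units on $\Theta$ and the $t_i$ are regular. Let
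$$
Z_i\subset\bA^{k+3}_K
$$
be the hypersurface \eqref{eqn:chain} with coefficients $b_i,t_i$. Every hypersurface \eqref{eqn:chain} with $b\neq0$ is geometrically integral: over an algebraic closure it takes the form $\xi'\eta'=c(w)$ with $c\neq 0$.

\begin{prop}
\label{prop:special}
There is a closed subscheme $Y\subset N$, containing $\cF_0\cap N$, such that
$$
Y\times_T\mathrm{Spec}\,K\simeq Z_1\times_KZ_2\times_KZ_3.
$$
The generic point of this product maps to a point of $\cF_0$ at which $\cF$ is smooth over $\bC[[\eps]]$.
\end{prop}

The proof occupies the next two subsections.

\subsection{Derivatives along the base}

Regard $f,g,h$ as sections of the bundle $\cE$ of cubic forms on the tautological subbundle of $M$. It has rank ten. Near $\Sigma$, the section $f$ is pulled back from $\Gr(3,V)$, so we may compute its derivatives there.

Let $(v_1,v_2,v_3)\in\Theta$, normalized by $A_{11}(v_i)=1$. A tangent vector to $\Gr(3,V)$ at $\Pi$ is a triple $(a_1,a_2,a_3)\in(V/\Pi)^3$. Lift the $a_i$ to $V$ and expand
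$$
f\Bigl(\sum s_i(v_i+\eps a_i)\Bigr).
$$
By \eqref{eqn:singular}, the coefficients of the ten monomials are
\begin{align}
s_i^3:&\quad \eps^2H_{v_i}(a_i)+O(\eps^3),\label{eqn:iii}\\
s_i^2s_j:&\quad 6\eps\,\phi(v_i,a_i,v_j)+O(\eps^2),\label{eqn:iij}\\
s_1s_2s_3:&\quad 6\eps\,\theta(a_1,a_2,a_3)+O(\eps^2),\notag
\end{align}
where
$$
\theta=\phi(a_1,v_2,v_3)+\phi(v_1,a_2,v_3)+\phi(v_1,v_2,a_3).
$$
The six linear forms in \eqref{eqn:iij} are independent, because $v_j,v_l$ are independent modulo the kernel $V_{v_i}$ of $H_{v_i}$. They vanish on $\bigoplus_i V_{v_i}$, while $\theta$ does not, by Proposition~\ref{prop:base}(2). Hence
$$
df:N\ra\cE|_\Sigma
$$
has constant rank seven. Let $\cK$ and $\cC$ be its kernel and cokernel. Over $\Theta$, the bundle $\cC$ is trivialized by evaluating cubic forms at the three marked points of the plane.

We identify $\cK$ over $K$. The vectors $v_j,v_l$ span a totally isotropic plane in $V/V_{v_i}$. Let $\Pi_i^\perp\subset V$ be the orthogonal of $\Pi$ for $H_{v_i}$, and put
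$$
N_i=\Pi_i^\perp/(V_{v_i}+\Pi).
$$
By \eqref{eqn:hessian} and Witt cancellation, the form induced by $H_{v_i}$ on $N_i$ is isometric to $\langle1,b_i\rangle$.

The kernel of $df$ on the tangent space of $\Gr(3,V)$ is the hyperplane $\theta=0$ in $\bigoplus_i\Pi_i^\perp/\Pi$. Since $\Theta\dashrightarrow T$ is generically \'etale, the tangent space of $T$ is the hyperplane $\theta=0$ in $\bigoplus_i(V_{v_i}+\Pi)/\Pi$. As $\theta$ is nonzero on the latter sum, the quotient is
\begin{equation}
\label{eqn:kernel}
\cK\simeq N_1\oplus N_2\oplus N_3.
\end{equation}

\subsection{The chart of the blowup}

Locally near a point of $\Sigma$, split $\cE=\cE'\oplus\cE''$ so that $\cE'|_\Sigma$ is the image of $df$. Denote the components of sections accordingly. Then $f'$ vanishes along $\Sigma$, and $f''$ vanishes there to order two.

Near $N$, the ideal of $\Sigma\times\{0\}$ pulls back to $(\eps)$ on $\cM$. Thus
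\begin{equation}
\label{eqn:chart}
\eps^{-1}f_\eps'=0,\qquad \eps^{-2}f_\eps''=0
\end{equation}
are ten regular equations. They define $F_\eps$ on the generic fiber, so they hold on $\cF$. On $N$, the first seven cut out $\cK$. On $\cK$, the last three say that the quadratic term of $f$ and the value of $g$ have sum zero in $\cC$. These conditions do not depend on the splitting, and they define $Y$.

A point of $\Sigma$ over $\Pi$ is given by the images $w_i\in\bA^{k+1}$ of the $v_i$. By \eqref{eqn:iii} and \eqref{eqn:kernel}, the equations of $Y$ over $K$ are
$$
H_{v_i}(a_i)+g(v_i,w_i)=0,\qquad (a_i,w_i)\in N_i\times\bA^{k+1},\qquad i=1,2,3.
$$
These are the equations of $Z_1\times Z_2\times Z_3$. At the image of its generic point, $Y$ is smooth of dimension
$$
5+3(k+2)=3n-13=\dim N-10.
$$
By the Jacobian criterion, the scheme \eqref{eqn:chart} is smooth over $\bC[[\eps]]$ at this point. Being flat there, it agrees locally with $\cF$. This proves Proposition~\ref{prop:special}. \qed

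\section{Diagonals of the fibers}
\label{sect:diagonal}

Put $L=K(Z_1\times Z_2\times Z_3)$. Let $\delta_i\in Z_i(L)$ be the tautological point, and let $\overline Z_i$ be the projective closure of $Z_i$.

\begin{prop}
\label{prop:fiber}
Every point of $\overline Z_i(L)$ that is $R$-equivalent to $\delta_i$ lies in $Z_i(L)$.
\end{prop}

We derive this from a statement about cycles. Let a finite group $G$ act faithfully on a geometrically integral affine variety $Z$ over a field. We say that $(Z,G)$ has \emph{essential diagonal} if, for every dense invariant open $U\subset Z$ on which $G$ acts freely,
$$
[\Delta_U/G]\neq0\quad\text{in}\quad \Ch\bigl((U\times U)/G\bigr).
$$
Here $G$ acts diagonally on $U\times U$. When $G$ is trivial we omit it.

\subsection{Ch\^atelet surfaces}

In this subsection and the next, $\kappa$ is a field and $b\in\kappa^\times$ is not a square. For $k\ge0$, put
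$$
C_k=\Bigl\{\xi^2+b\eta^2+z^3-z+\sum_{m=1}^k y_{m-1}y_m^2=0\Bigr\}\subset\bA^{k+3}_\kappa,\qquad y_0:=1.
$$
The group $G_k=\mu_{2^k}$ acts faithfully on $C_k$. It fixes $\xi,\eta,z$, and
$$
\zeta\cdot y_m=\zeta^{(-2)^{k-m}}y_m.
$$
We begin with the classical Galois-theoretic obstruction for Ch\^atelet surfaces; see \cite{CTSSD}.

\begin{lemm}
\label{lemm:chatelet}
The surface $C_0$ has essential diagonal.
\end{lemm}

\begin{proof}
Let $C\ra\bP^1_z$ be the standard smooth projective conic bundle containing $C_0$. It has four singular fibers, over $0,\pm1,\infty$, each a pair of lines conjugate over $\kappa(\sqrt b)$. Over that field it has a section. So the Galois group acts on the rank six lattice $P=\Pic(C_{\bar\kappa})$ through an involution, with eigenspaces of ranks two and four for $+1$ and $-1$.

A lattice with an involution is a sum of trivial, sign, and regular representations. Here the sign representation occurs at least twice. Hence $H^1(\kappa,P)$ is nonzero, and it is killed by two.

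If the diagonal were not essential, the localization sequence would give
$$
[\Delta_C]=2\Xi_0+\Xi_1+\Xi_2\quad\text{in }\CH^2(C\times C),
$$
with $\Xi_1$ supported on $C\times E$ and $\Xi_2$ on $E\times C$, for some curve $E\subset C$. The action of $\Xi_1$ on $P$ factors through the permutation module $\CH_1(E_{\bar\kappa})$. The action of $\Xi_2$ is adjoint to that of its transpose. As $P$ is unimodular, it also factors through a permutation module. Both therefore act as zero on $H^1(\kappa,P)$, and so does $2\Xi_0$. But $\Delta_C$ acts as the identity, a contradiction.
\end{proof}

\subsection{Lengthening the chain}

\begin{lemm}
\label{lemm:chain}
The pair $(C_k,G_k)$ has essential diagonal for every $k\ge0$.
\end{lemm}

\begin{proof}
We argue by induction, starting from Lemma~\ref{lemm:chatelet}. Let $k\ge1$ and write $G=G_k$, $G'=G_{k-1}$. The element $-1\in G$ changes the sign of $y_k$ alone. Its fixed locus is the divisor $C_{k-1}=\{y_k=0\}$, on which $G$ acts through
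$$
G\ra G',\qquad \zeta\mapsto\zeta^{-2}.
$$
Put $d=\dim C_{k-1}\ge2$.

Suppose that the diagonal vanishes for some dense invariant open $U'\subset C_k$ with free action. Remove from $C_k$ its singular locus, the locus $y_{k-1}=0$, and all irreducible components of $C_k\setminus U'$ other than $C_{k-1}$. This leaves a smooth invariant open set $U$. The divisor $D=U\cap\{y_k=0\}$ is smooth and dense in $C_{k-1}$, the group $G'$ acts freely on $D$, and $U\setminus D\subset U'$. Put $W=D\times D$.

We use equivariant Chow groups \cite{EG}, modulo two. Let $e\in\Ch^1_G(\mathrm{Spec}\,\kappa)$ be the Chern class of the tautological character of $G$. Since $D$ is cut out by $y_k$, its normal bundle in $U$ has class $e$.

\smallskip
\emph{Step 1: pullback identifies}
\begin{equation}
\label{eqn:polynomial}
\Ch_G(W)=\Ch(W/G')[e],
\end{equation}
\emph{a polynomial ring.} In codimension at most $r$, the left side is computed on $(W\times(\bA^{r+1}\setminus0))/G$, where $G$ acts on $\bA^{r+1}$ by scalars. The function $y_{k-1}$ on the first factor of $W$ is a unit of weight $-2$. So $(p,a)\mapsto([p],y_{k-1}(p)\,a^{\otimes2})$ identifies this quotient with
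$$
W/G'\times\cO_{\bP^r}(-2)^\times,
$$
where the last factor is the complement of the zero section. The class of $\cO(-2)$ vanishes modulo two, and the hyperplane class pulls back to $e$. The Chow ring modulo two is thus $\Ch(W/G')[e]/(e^{r+1})$, which gives \eqref{eqn:polynomial}.

\smallskip
\emph{Step 2: for $\alpha\in\Ch^d_G(D\times U)$ there is $\beta\in\Ch^d(D/G')$ with}
\begin{equation}
\label{eqn:restriction}
\alpha|_W\equiv \mathrm{pr}_1^*\beta\pmod e.
\end{equation}
Forgetting $y_k$ identifies $(U\setminus D)/\{\pm1\}$ with an open subset of the linear representation $\bA^{k+2}$ of $G'$. Hence $(D\times(U\setminus D))/G$ is open in the vector bundle
$$
(D\times\bA^{k+2})/G'\ra D/G',
$$
and all its cycle classes are pulled back from $D/G'$. By localization, $\alpha$ is the sum of a class $\mathrm{pr}_1^*\beta$ and a class pushed forward from $W$. The self-intersection formula shows that the latter restricts on $W$ to a multiple of $e$.

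\smallskip
\emph{Step 3: restriction of the diagonal.} By assumption, $[\Delta_U]\in\Ch_G^{d+1}(U\times U)$ vanishes on $(U\setminus D)\times(U\setminus D)$. It is therefore the sum of the pushforwards of classes
$$
\alpha_1\in\Ch^d_G(D\times U),\qquad\alpha_2\in\Ch^d_G(U\times D).
$$
The diagonal meets $D\times U$ transversally in $\Delta_D$, which lies in the divisor $W$. So $[\Delta_U]|_W=e[\Delta_D]$, and restriction to $W$ gives
$$
e[\Delta_D]=e\,\alpha_1|_W+e\,\alpha_2|_W.
$$
By \eqref{eqn:polynomial} we may cancel $e$. Next we reduce modulo $e$, and apply \eqref{eqn:restriction} to $\alpha_1$ and, symmetrically, to $\alpha_2$. We obtain
$$
[\Delta_D/G']=\mathrm{pr}_1^*\beta_1+\mathrm{pr}_2^*\beta_2\quad\text{in }\Ch^d(W/G').
$$
Since $d>0$, the classes $\beta_1,\beta_2$ vanish on a dense open subset of $D/G'$. This contradicts the induction hypothesis.
\end{proof}

\subsection{Twisting by a uniformizer}

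\begin{lemm}
\label{lemm:twist}
Let $\cO\supset\bC$ be a discrete valuation ring with fraction field $E$ and uniformizer $t$. Let $b$ be a unit whose residue is not a square. Then, for $k\ge1$, the hypersurface $Z$ over $E$ defined by \eqref{eqn:chain} has essential diagonal.
\end{lemm}

\begin{proof}
Let $\cO'=\cO[s]/(s^{2^k}-t)$, with fraction field $E'$. The substitution
$$
y_m=s^{(-1)^m2^{k-m}}\,y'_m,\qquad m=1,\dots,k,
$$
identifies $Z_{E'}$ with the generic fiber of the $\cO'$-scheme
$$
\cZ=\Bigl\{\xi^2+b\eta^2+z^3-z+\sum_{m=1}^ky'_{m-1}y_m'^{\,2}=0\Bigr\},\qquad y_0':=1.
$$
The group $G=\mathrm{Gal}(E'/E)$ acts on $\cZ$, fixing the original coordinates. If $\zeta$ denotes its character on $y'_k$, then $\zeta$ is faithful and the character on $y'_m$ is $\zeta^{(-2)^{k-m}}$. So the special fiber, with its action, is $(C_k,G_k)$ over the residue field of $\cO$.

Suppose that $[\Delta_U]=0$ in $\Ch(U\times_EU)$ for a dense open $U\subset Z$. Remove from $\cZ$ the closure of $(Z\setminus U)_{E'}$, the nonsmooth locus, and the locus $y_k'=0$. We get an invariant open set $\cU$, with free action, whose special fiber $U_0$ is dense in $C_k$.

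On $(\cU\times_{\cO'}\cU)/G$, the subscheme $(U_0\times U_0)/G$ is a principal divisor. It is defined by the invariant function $s\,(y_k')^{(-1)^k}$ from the first factor. Its complement is open in $U\times_EU$. Intersection with a principal divisor kills the cycles supported on it, so it induces a specialization map on the Chow groups of the complement \cite[\S2.6 and Chapter 20]{Fulton}. This map sends the diagonal to $[\Delta_{U_0}/G]$, which must then vanish modulo two. This contradicts Lemma~\ref{lemm:chain}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fiber}}

Put $E=K(Z_j\times Z_l)$, so that $L=E(Z_i)$. We first check that Lemma~\ref{lemm:twist} applies to $Z_{i,E}$.

The fiber of the $i$th projection $\Theta\ra S$ over the generic point of $\Gamma$ defines a discrete valuation ring $\cO_K$ of $K$. It has uniformizer $t_i$, and its residue field is a regular extension of $\bC(\Gamma)$. The equations of $Z_j\times Z_l$ define a flat $\cO_K$-scheme. Its closed fiber is geometrically integral, since $b_j$ and $b_l$ are units.

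The local ring at the generic point of that fiber is a discrete valuation ring of $E$. It again has uniformizer $t_i$, and its residue field is again regular over $\bC(\Gamma)$. By \eqref{eqn:nonsquare}, the residue of $b_i$ is not a square. Hence $Z_{i,E}$ has essential diagonal.

Suppose that $\delta_i$ is $R$-equivalent to a point of $(\overline Z_i\setminus Z_i)(L)$. The two points are then rationally equivalent, so $[\delta_i]=0$ in
$$
\CH_0(Z_{i,L})=\varinjlim_U\CH^{k+2}(U\times_EZ_{i,E}),
$$
where $U$ runs over the dense open subsets of $Z_{i,E}$. Thus the diagonal vanishes on some $U\times_EU$, a contradiction. \qed

\section{Proof of Theorem~\ref{theo:main}}
\label{sect:proof}

We need the specialization of $R$-equivalence, due to Koll\'ar and Madore. It makes no assumption on the singularities.

\begin{theo}[\cite{Kollar,Madore}]
\label{theo:specialization}
Let $\mathcal Y$ be a projective scheme over a complete discrete valuation ring. If two rational points of the generic fiber are $R$-equivalent, then their reductions are $R$-equivalent on the special fiber.
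\end{theo}

For $5\le n\le8$, the variety $F(X)$ carries a nonzero canonical form by \eqref{eqn:numerics}, so it is not even unirational. From now on let $n\ge9$. We keep the notation of Sections~\ref{sect:special} and~\ref{sect:diagonal}.

Let $\tau\in T(L)$ be the point given by $\bC(T)\subset K\subset L$. By Proposition~\ref{prop:special}, the $L$-points of $\cF_0\cap N$ over $\tau$ can be written as triples $(P_1,P_2,P_3)$ with $P_i\in Z_i(L)$. One of them is
$$
\delta=(\delta_1,\delta_2,\delta_3)\in\cF_0(L).
$$

\smallskip
(1) \emph{The point $\delta$ is not $R$-equivalent on $\cF_{0,L}$ to a point of $\cF_0(\bC)$.}

Let $\mathcal P\subset\cF_0(L)$ be the set of those triples for which each $P_i$ is $R$-equivalent to $\delta_i$ on $\overline Z_{i,L}$. Let $\gamma:\bP^1_L\ra\cF_{0,L}$ be a morphism with $\gamma(0)\in\mathcal P$. Then $\gamma^{-1}(N)$ is a neighborhood of $0$. The curve $\pi\circ\gamma$ passes through the generic point of $T$, which is not uniruled by Proposition~\ref{prop:base}. So it is constant, with value $\tau$.

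Hence $\gamma$ is given near $0$ by three maps $\gamma_i$ to $Z_{i,L}$, and these extend to morphisms $\bP^1_L\ra\overline Z_{i,L}$. Each $\gamma_i(\infty)$ is $R$-equivalent to $\delta_i$, so it lies in $Z_i(L)$ by Proposition~\ref{prop:fiber}. Thus $(\gamma_1,\gamma_2,\gamma_3)$ is defined at $\infty$ as a map to $N_L$. Since $\cM_0$ is separated, it agrees with $\gamma$ there, and $\gamma(\infty)\in\mathcal P$.

This shows that $\mathcal P$ is a union of $R$-equivalence classes. It contains $\delta$. It contains no point of $\cF_0(\bC)$, because its points lie over the generic point of $T$.

\smallskip
(2) \emph{The variety $F_\eps$ is not retract rational over an algebraic closure of $\bC((\eps))$.}

The coefficients of $f_\eps$ are algebraically independent over $\bQ$. So $F_\eps$ is smooth and geometrically connected, of dimension $3n-13$. Suppose that it is geometrically retract rational. Then, over some $\bC((\eps^{1/r}))$, there is a dense open subset $F^\circ$ whose identity factors through an open subset of affine space. Any two points of $F^\circ$, over any extension, are joined by a rational curve in $F_\eps$. Choose a point $Q\in F^\circ(\bC((\eps^{1/r})))$. Its reduction lies in $\cF_0(\bC)$.

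By Proposition~\ref{prop:special} and Hensel's lemma, $\delta$ lifts to a point $P\in\cF(L[[\eps^{1/r}]])$. The image of $\delta$ in $\cF_0$ has closure of dimension $3n-13$. The closure of $F_\eps\setminus F^\circ$ has special fiber of smaller dimension. So $P$ gives a point of $F^\circ$, and is $R$-equivalent to $Q$ over $L((\eps^{1/r}))$. Theorem~\ref{theo:specialization} now contradicts (1).

\smallskip
Finally, let $X$ be a complex cubic whose coefficients are algebraically independent over $\bQ$. There is an embedding of the abstract field $\bC$ into an algebraic closure of $\bC((\eps))$ that sends these coefficients to those of $f_\eps$. Under it, $F(X)$ becomes $F_\eps$. Retract rationality is preserved by field extensions, so (2) shows that $F(X)$ is not retract rational. \qed

\begin{rema}
\label{rema:lines}
A plane through three points of $S$ supplies two isotropic directions at each of them. This is exactly what removes the hyperbolic part of \eqref{eqn:hessian}. A secant line supplies only one, and the resulting factors are rational. The construction therefore gives no obstruction for the variety of lines on a cubic. Moreover, step (1) uses rational curves in an essential way, and we do not claim that $F(X)$ fails to have a decomposition of the diagonal.
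\end{rema}

\end{document}
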